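# Linear bounds for the syzygies of Koszul algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avramov, Conca and Iyengar asked whether a Koszul algebra defined by $g$ quadrics has Betti numbers at most $\binom gi$, and hence projective dimension at most $g$. We prove this for all $g$ when the defining ideal has height at most two. For arbitrary Koszul algebras in characteristic zero, we prove that the projective dimension is at most $3g-2$, the regularity is at most $g$, and the Betti numbers are at most $\binom{4g-2}{i}$.

## 1. Introduction

Let $Q=k[x_1,\dots,x_n]$, and let $R=Q/I$ be a Koszul algebra, with $I$ minimally generated by $g\ge1$ quadrics. Betti numbers, projective dimension and regularity are taken over $Q$. Avramov, Conca and Iyengar [ACI, Question 6.5] asked whether

$$\beta_i(R)\le\binom gi\quad\text{for all }i,\qquad\text{and in particular}\qquad \operatorname{pd}R\le g. \tag{Q}$$

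**Previous results.** The Taylor resolution gives (Q) for LG-quadratic algebras. Boocher, Hassanzadeh and Iyengar [BHI] proved (Q) for $g\le3$. Mastroeni [M] proved it for almost complete intersections, and Mantero and Mastroeni [MM] for $g=4$. Recently Mantero, Mastroeni and McCullough [MMM] showed that Koszul licci ideals are LG-quadratic.

For arbitrary Koszul algebras, the best bounds on $\operatorname{pd}R$ in terms of $g$ that I know of are those valid for all ideals of quadrics:

- $2^{g+1}(g-2)+4$ in general [AH];
- $2g-2$ in height two [HMMS];
- $\max\{3g+1,4g-10\}$ in height three [GMM].

No linear bound holds for all ideals of quadrics, since there are examples of height $c$ and projective dimension $c(g-c+1)$ [Mc].

**New results.** The first theorem proves (Q) up to a constant factor in $g$, for all Koszul algebras in characteristic zero or large characteristic.

**Theorem 1.**

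1. If $\operatorname{char}k\ne2$, then $\operatorname{pd}R\le 3g-2$. In characteristic two, $\operatorname{pd}R\le g^2+2g$.
2. If $\operatorname{char}k=0$ or $\operatorname{char}k>3g$, then
$$\beta_{i,i+p}(R)\le\binom gp\binom{\operatorname{pd}R}{i-p}\quad\text{for all }i,p.$$
Consequently $\operatorname{reg}R\le g$ and $\beta_i(R)\le\binom{4g-2}{i}$.

The second theorem proves (Q) exactly, for any number of quadrics.

**Theorem 2.** If $\operatorname{ht}I\le2$, then $\beta_i(R)\le\binom gi$ for all $i$, over any field.

Height two is the essential case of both [BHI] and [MM], so Theorem 2 extends those results from $g=3,4$ to all $g$. It also covers rings that are not LG-quadratic, such as Conca's example [C].

The third theorem gives bounds independent of $g$. Let $c=\operatorname{ht}I$, and let $b$ be the largest height of an associated prime of $I$.

**Theorem 3.**

1. If $k$ is algebraically closed, $\operatorname{char}k\neq2$ and $R$ is reduced, then $\operatorname{pd}R\le 2c+2b$. In particular, a Koszul domain has $\operatorname{pd}R\le4c$, and so $\operatorname{pd}R\le g$ whenever $g\ge4c$.
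2. If $\operatorname{char}k=0$, then $\operatorname{reg}R\le b$.

Both regularity bounds are attained by complete intersections. I do not settle (Q) in full.

**Method.** We construct explicit representatives for Koszul homology from the quadratic dual algebra. The argument uses Priddy's resolution [P] and the classical formalism of twisting cochains. It is an explicit counterpart of the minimal model arguments of [ACI, BHI]. Representing Koszul cycles by Jacobians goes back to Herzog [H]. The coefficient matrix used in Section 5 also underlies [HMMS, MM].

**Conventions.** We extend $k$ to be algebraically closed. Factoring out a regular linear form preserves Koszulness [BF], the graded Betti numbers and the height of $I$. Thus for Theorems 1 and 2 we may *reduce to depth zero*, where $n=\operatorname{pd}R$. Put $V=Q_1$ and $W=I_2$, and regard polynomials as functions on $V^*$.

## 2. Koszul cycles from the quadratic dual

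Let $\mathcal R=\ker(V\otimes V\to R_2)$, and let $U=T(V^*)/(\mathcal R^\perp)$ be the quadratic dual of $R$. Let $\xi_1,\dots,\xi_n\in U_1=V^*$ be dual to the variables. Brackets denote graded commutators.

The surjection $\mathcal R\to W$ embeds $W^*$ in $U_2=\mathcal R^*$. For $u,v\in V^*$, the element $u^2\in W^*$ is evaluation at $u$. Hence $[u,v]=uv+vu\in W^*$ sends $f$ to its derivative at $u$ in the direction $v$.

Fix $m\le n$, and let $\Lambda$ be the exterior algebra on $\theta_1,\dots,\theta_m$. Put
$$\iota_j=\partial/\partial\theta_j,\qquad d=\sum_{j\le m}x_j\iota_j.$$
Then $K=(R\otimes\Lambda,d)$ is the Koszul complex on $x_1,\dots,x_m$. We call the degree in the $x$'s the *weight*. For $m=n$, the homology of $K$ in $\theta$-degree $i$ and weight $p$ has dimension $\beta_{i,i+p}(R)$.

We compute in the algebra $Q\otimes\Lambda\otimes U$, in which the $x_i$ are central, the $\theta_j$ and $\xi_l$ are odd, and $\theta_j\xi_l=-\xi_l\theta_j$. Put $\tau=\sum_{i=1}^nx_i\xi_i$. Then $\tau^2=0$ modulo $I$.

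The graded dual $U^\vee$ is a left $U$-module by $(u\varphi)(u')=\varphi(u'u)$. Priddy's theorem [P] says that, since $R$ is Koszul, $(R\otimes U^\vee,\tau)$ is a resolution of $k$.

The relations of $U$ are symmetric tensors. Therefore $\partial_j\xi_l=\delta_{jl}$ defines odd derivations $\partial_j$ of $U$. They anticommute and have square zero. Extend them as odd derivations that kill $Q\otimes\Lambda$.

A *gauge* is an element $\gamma\in\bigoplus_i\Lambda^i\otimes U_i$ with constant term $1$ such that
$$\partial_j\gamma=-\theta_j\gamma\qquad(1\le j\le m).$$
A gauge is even and invertible. Define
$$\alpha=\gamma\tau\gamma^{-1}-d(\gamma)\gamma^{-1}\ \in\ \bigoplus_i V\otimes\Lambda^i\otimes U_{i+1}.$$
Let $\mathcal L\subseteq V\otimes\Lambda$ be the span of the coefficients of $\alpha$ with respect to a basis of $U$. It is graded by $\theta$-degree. Let $\mathcal L^p\subseteq Q_p\otimes\Lambda$ be the span of the products of $p$ elements of $\mathcal L$, with $\mathcal L^0=k$.

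**Proposition 2.1.** For every gauge, every homology class of $K$ of weight $p$ is represented by the image of an element of $\mathcal L^p$.

*Proof.* Let $B=\bigcap_{j\le m}\ker\partial_j$, a graded subalgebra of $U$.

*Step 1: $U$ is a free right $B$-module of rank $2^m$.* Put $U^{(j)}=\bigcap_{i\le j}\ker\partial_i$. The identity $u=\partial_j(\xi_ju)+\xi_j\partial_ju$ gives $U^{(j-1)}=U^{(j)}\oplus\xi_jU^{(j)}$. Multiplication by $\xi_j$ is injective on $U^{(j)}$, with left inverse $\partial_j$. The claim follows by induction.

*Step 2: $\alpha\in Q\otimes\Lambda\otimes B_{>0}$.* We have $\partial_j(\gamma^{-1})=\theta_j\gamma^{-1}$, $\partial_j\tau=x_j$ and $\partial_jd\gamma=x_j\gamma-\theta_jd\gamma$. Since $\theta_j$ anticommutes with the odd elements $\tau$ and $d\gamma$, the Leibniz rule gives
$$\partial_j(\gamma\tau\gamma^{-1})=x_j=\partial_j\bigl(d(\gamma)\gamma^{-1}\bigr).$$
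Hence $\partial_j\alpha=0$.

*Step 3: an acyclic complex.* From now on we work modulo $I$. As operators, $d+\alpha=\gamma(d+\tau)\gamma^{-1}$. Hence $d\alpha=-\alpha^2$, and so $d\mathcal L\subseteq\mathcal L^2$ in $K$. Every graded left $B$-module $M$ gives a complex
$$C(M)=(K\otimes M,\ d+\alpha),$$
whose differential raises weight by one. Write $H^p(M)$ for its homology in weight $p$.

Multiplication by $\gamma$ identifies $(K\otimes U^\vee,d+\tau)$ with $C(U^\vee)$. By Priddy's theorem, the former has homology $\Lambda$, of dimension $2^m$. By Step 1, the latter is a direct sum of $2^m$ copies of $C(B^\vee)$. So the homology of $C(B^\vee)$ is one-dimensional. It is spanned by the weight-zero cycle $1\otimes\varepsilon$, where $\varepsilon$ is the augmentation of $B$.

*Step 4: dimension shifting.* We claim that if $M$ vanishes in high degrees, then every class in $H^p(M)$ has a representative in $\mathcal L^p\otimes M$. The proposition is the case $M=k$.

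The map $\mu\mapsto(u\mapsto u\mu)$ embeds $M$ in $J=B^\vee\otimes_kM$, where $B$ acts on the first factor. Both $J$ and $J/M$ vanish in high degrees. By Step 3, $H^p(J)=0$ for $p>0$, and all weight-zero cycles of $C(J)$ have $\theta$-degree zero. This proves the claim for $p=0$.

For $p>0$, the connecting map $H^{p-1}(J/M)\to H^p(M)$ is surjective. By induction, represent a class of $H^{p-1}(J/M)$ in $\mathcal L^{p-1}\otimes J/M$. Lift it to $\mathcal L^{p-1}\otimes J$ and apply $d+\alpha$. The result lies in
$$(\mathcal L^p\otimes J)\cap(K\otimes M)=\mathcal L^p\otimes M.\qquad\square$$

## 3. Projective dimension

For a subspace $Z\subseteq V^*$, let $H(Z)\subseteq W^*$ be the span of the elements $z^2$ with $z\in Z$. It contains $[Z,Z]$, and its dimension equals that of the space of restricted quadrics $W|_Z$. Put
$$\nu(Z)=\operatorname{codim}Z+\dim H(Z).$$
In particular, $\nu(V^*)=g$.

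**Lemma 3.1.** Every subspace $Z_0$ contains a subspace $Z$ with $\nu(Z)\le\nu(Z_0)$ and $[Z,H(Z)]=0$.

*Proof.* Take $Z\subseteq Z_0$ minimal with $\nu(Z)\le\nu(Z_0)$, and suppose $[Z,H(Z)]\neq0$. Then for some $\lambda\in U_3^*$ the pairing $\lambda([z,w])$ on $Z\times H(Z)$ has rank $r>0$. Its left and right kernels $Z'$ and $H'$ both have codimension $r$. For $z\in Z'$ and $u\in Z$,
$$\lambda([u,z^2])=-\lambda([z,[z,u]])=0.$$
Thus $H(Z')\subseteq H'$, and so $\nu(Z')\le\nu(Z)$. This contradicts minimality. $\square$

Now let $Z$ satisfy $[Z,H]=0$, where $H=H(Z)$. Choose coordinates with $Z=\langle\xi_1,\dots,\xi_m\rangle$. Put $h=\dim H$ and
$$a(u)=\dim\bigl(([Z,u]+H)/H\bigr)\le g-h\qquad(u\in V^*).$$

**Lemma 3.2.** Assume $\operatorname{char}k\ne2$ or $h=0$. There is a gauge with the following properties.

1. The value at $u\in V^*$ of any element of any $\mathcal L^p$ has $\theta$-degree at most $2a(u)+h$.
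2. If $h=0$, this value has $\theta$-degree at most $a(u)$, and $\mathcal L$ does not involve $x_1,\dots,x_m$.

*Proof.* Put $\theta=\sum_{j\le m}\theta_j\xi_j$ and $w_{ij}=[\xi_i,\xi_j]$ for $i,j\le m$. The $w_{ij}$ lie in $H$, so they commute with $Z$ and with each other. Define
$$\gamma=(1+\theta_1\xi_1)\cdots(1+\theta_m\xi_m)\prod_{i<l\le m}\bigl(1+\tfrac12\theta_i\theta_lw_{il}\bigr).$$
When $h=0$, omit the terms involving $\frac12$, here and in (3.2). The derivation $\partial_j$ kills every factor except $1+\theta_j\xi_j$, so $\gamma$ is a gauge.

For $v\in V^*$ we have
$$(1+\theta_j\xi_j)\,v\,(1+\theta_j\xi_j)^{-1}=v+\theta_j[\xi_j,v]. \tag{3.1}$$
Using this to differentiate the product gives
$$\iota_j(\gamma)\gamma^{-1}=\xi_j+\theta_j\xi_j^2+\sum_{i<j}\theta_iw_{ij}+\tfrac12\sum_{l>j}\theta_lw_{jl}-\tfrac12\sum_{i<j}\theta_iw_{ij}.$$
Identify $\Lambda$ with $\bigwedge Z^*$, and write $\iota_z$ for contraction with $z\in Z$. The last formula says that
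$$\iota_z(\gamma)\gamma^{-1}=z+\tfrac12[\theta,z]. \tag{3.2}$$
These equations and the constant term determine $\gamma$: for a second solution $\tilde\gamma$, every $\iota_z$ kills $\tilde\gamma^{-1}\gamma$. Therefore $\gamma$ does not depend on the choice of basis of $Z$.

Fix $u\in V^*$, and put $z=\sum_{j\le m}x_j(u)\xi_j$. Evaluation at $u$ turns $\tau$ into $u$ and $d$ into $\iota_z$. By (3.1), $\gamma z\gamma^{-1}=z+[\theta,z]$. With (3.2) this gives
$$\alpha(u)=\begin{cases}\gamma v\gamma^{-1}-z/2,\quad v=u-z/2,&\text{if }h>0,\\ \gamma v\gamma^{-1},\quad v=u-z,&\text{if }h=0.\end{cases}$$
In particular, when $h=0$, $\alpha$ does not involve $x_1,\dots,x_m$.

Put $a=a(u)$. The subspace $Y=\{y\in Z:[y,v]\in H\}$ has codimension $a$ in $Z$, since $u-v\in Z$. The subspace $Y_0=\{y\in Z:[y,v]=0\}$ has some codimension $a'\le h$ in $Y$. Compute $\gamma$ in a basis of $Z$ such that
$$Y=\langle\xi_{a+1},\dots,\xi_m\rangle,\qquad Y_0=\langle\xi_{a+a'+1},\dots,\xi_m\rangle.$$
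Write $\gamma=\gamma'\gamma''$, where $\gamma''$ collects the factors all of whose indices exceed $a$.

For $y,y'\in Y$ we have
$$[[y,y'],v]=[y,[y',v]]+[y',[y,v]]=0.$$
So the $w_{il}$ occurring in $\gamma''$ commute with $v$. Then (3.1) yields
$$\gamma v\gamma^{-1}=\gamma'v\gamma'^{-1}+\sum_{a<j\le a+a'}\theta_j[\xi_j,v].$$
Hence all coefficients of $\alpha(u)$ lie in the subalgebra of $\Lambda$ generated by
$$\theta_1,\dots,\theta_{a+a'}\qquad\text{and}\qquad\theta_i\theta_l\quad(i\le a,\ l\le m).$$
A nonzero monomial in this subalgebra contains at most $a$ variables of index greater than $a+a'$. Its degree is therefore at most $2a+a'\le2a+h$.

If $h=0$, then $a'=0$ and the generators $\theta_i\theta_l$ are not needed. The degree is then at most $a$. $\square$

We use the depth sensitivity of the Koszul complex together with the Auslander–Buchsbaum formula:
$$H_i(K)=0\text{ for all }i>r\quad\Longrightarrow\quad\operatorname{pd}R\le n-m+r. \tag{3.3}$$

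**Proof of Theorem 1(1).** Suppose $\operatorname{char}k\ne2$. Apply Lemma 3.1 to $V^*$, obtaining $Z$ with $n-m\le g-h$.

If $h>0$, Lemma 3.2 shows that $\mathcal L^p$ has no component of $\theta$-degree above $2g-h$, since such a component vanishes at every point of $V^*$. By Proposition 2.1 and (3.3),
$$\operatorname{pd}R\le(g-h)+(2g-h)\le3g-2.$$
If $h=0$, the same argument gives $\operatorname{pd}R\le2g$. This suffices for $g\ge2$, and the case $g=1$ is trivial.

For the bound in characteristic two, reduce to depth zero and take $Z$ maximal with $H(Z)=0$. Since $H_m(K)\ne0$, Proposition 2.1 and Lemma 3.2(2) give $m\le g$. A complement of $Z$ in $\{u:[u,Z]=0\}$ has dimension at least $n-mg-m$. By maximality it contains no nonzero common zero of $W$, so its dimension is at most $g$. Hence $n\le g^2+2g$. $\square$

**Proof of Theorem 3(1).** Let $X\subseteq V^*$ be the zero set of $I$. Choose a smooth point $u_0\in X$ on a component of codimension $c$, and let $Z_0$ be the tangent space there.

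Near $u_0$, the ideal $I$ is generated by $c$ functions with independent differentials. If $f\in W$ has zero differential at $u_0$, its coefficients with respect to these generators vanish at $u_0$. The quadratic term of $f$ at $u_0$, which is $f$ itself, therefore vanishes on $Z_0$. Such $f$ form a subspace of codimension $c$ in $W$. Hence $\dim W|_{Z_0}\le c$ and $\nu(Z_0)\le2c$.

Take $Z\subseteq Z_0$ as in Lemma 3.1. For $u\in X$, the number $a(u)$ is at most the rank of the Jacobian matrix at $u$, which is at most $b$. Since $R$ is reduced, an element of $K$ that vanishes at every point of $X$ is zero. Proposition 2.1 and Lemma 3.2 give $H_i(K)=0$ for $i>2b+h$. By (3.3),
$$\operatorname{pd}R\le\nu(Z)+2b\le2c+2b.\qquad\square$$

## 4. Betti numbers and regularity

Take $m=n$. Let $f_1,\dots,f_g$ be a basis of $W$, and put $\nabla f=\sum_j\theta_j\,\partial f/\partial x_j$.

**Proposition 4.1.** Suppose $(n+1)!$ is invertible in $k$. Then every homology class of $K$ of $\theta$-degree $i$ and weight $p$ has a representative in
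$$\sum_{l_1<\dots<l_p}\Lambda^{i-p}\cdot\nabla f_{l_1}\cdots\nabla f_{l_p}.$$

*Proof.* Let $\theta=\sum_j\theta_j\xi_j$. Then $\theta^{n+1}=0$, $\partial_j\theta=-\theta_j$ and $d\theta=\tau$. So $\gamma=\exp\theta$ is a gauge. The standard formulas for conjugation by an exponential and for its derivative give
$$\alpha=\sum_{j=1}^n\Bigl(\frac1{j!}-\frac1{(j+1)!}\Bigr)(\operatorname{ad}\theta)^j\tau.$$
If $w_1,\dots,w_g\in W^*$ is the basis dual to the $f_l$, then $[\theta,\tau]=\sum_l\nabla f_l\,w_l$. Hence $\mathcal L\subseteq\sum_l\Lambda\cdot\nabla f_l$. The $\nabla f_l$ anticommute and have square zero, so Proposition 2.1 gives the result. $\square$

**Proof of Theorem 1(2).** Reduce to depth zero. Then $n=\operatorname{pd}R\le3g-2$, so Proposition 4.1 applies. The space displayed there has dimension at most $\binom gp\binom n{i-p}$, which is zero for $p>g$. Summing over $p$ gives
$$\beta_i(R)\le\binom{g+n}i\le\binom{4g-2}i.\qquad\square$$

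**Proof of Theorem 3(2).** The algebra $\operatorname{Tor}^Q(R,R)$ is the Koszul homology of $R\otimes_kR$ on the elements $x_j\otimes1-1\otimes x_j$. Multiplication $R\otimes_kR\to R$ induces a map of $R$-algebras
$$\operatorname{Tor}^Q(R,R)\longrightarrow R\otimes\Lambda.$$
For $f\in W$, write $f(x)-f(x')=\sum_j(x_j-x_j')F_j$. The cycle $\sum_jF_j\theta_j$ maps to $\nabla f$. So a product of $p$ elements $\nabla f_l$ lies in the image of $\operatorname{Tor}_p^Q(R,R)$.

If $p>b$, this Tor module vanishes after localizing at any associated prime of $R$. Its image in the free $R$-module $R\otimes\Lambda$ is therefore zero. Proposition 4.1 now gives $\beta_{i,i+p}(R)=0$ for all $i$. $\square$

## 5. Height two: proof of Theorem 2

Write $P_M=\sum_i\beta_i(M)t^i$. Inequalities between polynomials are coefficientwise. Reduce to depth zero.

If $\operatorname{ht}I=1$, then $I$ is principal, or $I=x\mathfrak a$ with $x$ a linear form and $\mathfrak a$ generated by linear forms. In both cases $P_R=(1+t)^g$.

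Otherwise, let $\mathfrak p\supseteq I$ be a minimal prime of height two. Two cases are immediate.

- Suppose $\mathfrak p$ contains no linear form. By Castelnuovo's classical bound, a nondegenerate variety of codimension two lies on at most three independent quadrics. So $g\le3$, and [BHI] applies.
- Suppose $\mathfrak p_1=kx$. Then $I=x\mathfrak a+(q)$, where $q\notin(x)$ and $\mathfrak a$ is generated by $g-1$ independent linear forms. The ideal $x\mathfrak a:q=x(\mathfrak a:q)$ is either $(x)$ or $x\mathfrak a$. A mapping cone gives $P_R\le(1+t)^g$.

It remains to treat $I\subseteq(x,y)$ in $Q=k[z_1,\dots,z_m,x,y]$.

### 5.1. The associated pencil

A *pencil* is a vector space $V$ with a subspace $G\subseteq V\oplus V$, whose elements we call columns. A *morphism* of pencils is a linear map $V\to V'$ carrying $G$ into $G'$. The *module* of a pencil is
$$N=(Qe_1\oplus Qe_2)/QG,\qquad Q=\operatorname{Sym}V,$$
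with $e_1,e_2$ in degree zero.

For our ideal, take $G=\{(v,v'):vx+v'y\in W\}$. It has dimension $g+1$ and contains $\kappa=(y,-x)$. Its module is $(x,y)R$, up to a shift.

The kernel of $(x,y)\colon Q^2\to Q$ is free on $\kappa$. So $G\to W$ identifies the syzygies of the columns with the syzygies of $I$, and $P_N=P_R+1+t$. We must therefore prove
$$P_N\le(1+t)^{\dim G-1}+1+t. \tag{5.1}$$

Three columns $c_1,c_2,c_3$ have a *Cramer syzygy*
$$\operatorname{cr}(c_1\wedge c_2\wedge c_3)=\det(c_2,c_3)\otimes c_1-\det(c_1,c_3)\otimes c_2+\det(c_1,c_2)\otimes c_3.$$
Those with $c_1=\kappa$ correspond to the Koszul syzygies of $I$. Since $R$ is Koszul, the syzygies of $I$ are generated by linear syzygies and Koszul syzygies [M, 2.8]. Let $\operatorname{Syz}_j\subseteq Q_j\otimes G$ denote the syzygies with coefficients of degree $j$. Then
$$\operatorname{Syz}_2=V\cdot\operatorname{Syz}_1+\operatorname{cr}\bigl(\kappa\wedge{\textstyle\bigwedge^2}G\bigr). \tag{5.2}$$
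This is an open condition on $\kappa\in G$. It therefore also holds with $\kappa$ replaced by a general element $\kappa'\in G$.

### 5.2. The blocks of the pencil

Let $s\ne0$ be a homogeneous socle element of $R$, of degree $p\ge1$. Apply Proposition 2.1 and Lemma 3.2(2) to $Z=\{x=y=0\}$ and the cycle $s\theta_1\cdots\theta_m$. There are no boundaries in $\theta$-degree $m$. So $s$ lifts to a form $\tilde s\in k[x,y]$, and $a(u)=m$ whenever $\tilde s(u)\ne0$. In particular, $s$ lies in the socle of $N$.

Change the coordinates $x,y$ so that $\tilde s(1,0)\ne0$. Write the generators of $I$ as the vector $Mz+q$, where $M$ and $q$ have entries in $k[x,y]$. Then $M(1,0)$ has rank $m$. Since $x\tilde s\in I$, the system $M(1,0)z+q(1,0)=0$ has no solution. So the augmented matrix has rank $m+1$. This says that $W$ spans $xV$ modulo $y$. Since $\kappa\in G$, the first projection $G\to V$ is surjective.

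By Kronecker's classification [G, Chapter XII], a pencil with surjective first projection is a direct sum of:

- a *regular part* $\{(v,Tv):v\in V_0\}$, where $T\in\operatorname{End}V_0$;
- indecomposable blocks $D_r$ ($r\ge1$), with basis $v_1,\dots,v_r$ and columns
$$(0,v_1),\ (v_1,v_2),\ \dots,\ (v_{r-1},v_r),\ (v_r,0).$$

Let $\sigma$ be the number of blocks $D_2$. Let $\mu$ be the degree of the minimal polynomial of $T$, with $\mu=0$ if $V_0=0$.

**Lemma 5.1.** No block $D_r$ with $r\ge3$ occurs. If $\sigma\ge1$, then $\sigma+\mu\le3$.

*Proof.* Let $G'$ be the column space of $D_r$, with $r\ge2$. The maximal minors of $D_r$ vanish only at the origin, so they generate an ideal of the generic height $r$. The Buchsbaum–Rim complex [E, §A2.6] is therefore the minimal resolution of the module of $D_r$. Hence $D_r$ has no linear syzygies, and $\operatorname{cr}$ is injective on $\bigwedge^3G'$.

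Let $\phi$ be a morphism from our pencil to $D_r$ with $\phi(G)=G'$. Applying $\phi$ to (5.2), with a general $\kappa'$, gives $\bigwedge^3G'=\phi(\kappa')\wedge\bigwedge^2G'$. This forces
$$r=2\quad\text{and}\quad\phi(\kappa')\ne0. \tag{5.3}$$
Taking $\phi$ to be the projection onto a block proves the first assertion.

Now let $r=2$, so that $\dim G'=3$. Each $\psi\in V_0^*$ gives a morphism $\phi_\psi(v)=\psi(Tv)v_1+\psi(v)v_2$ from the regular part to $D_2$. It sends the column $(v,Tv)$ to
$$\psi(T^2v)\,(0,v_1)+\psi(Tv)\,(v_1,v_2)+\psi(v)\,(v_2,0).$$
So, as $\psi$ varies, the images of the regular component of $\kappa'$ form a subspace of $G'$ of dimension $\min(3,\mu)$.

Suppose $\sigma\ge1$ and $\sigma+\mu>3$. Then the $\sigma$ components of $\kappa'$ in the blocks $D_2$ are linearly dependent modulo this subspace. Hence some nonzero linear combination of the projections onto these blocks, plus some $\phi_\psi$, kills $\kappa'$. This morphism maps $G$ onto $G'$, contradicting (5.3). $\square$

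### 5.3. The Betti numbers

Let $N_T$ be the module of the regular part, over $S=\operatorname{Sym}V_0$.

**Case $\sigma=0$.** The variable of a block $D_1$ annihilates $N$, so $N=N_T$. In positive degrees, $N_T$ agrees with
$$Se_2=S/(v\,Tv'-v'\,Tv:\ v,v'\in V_0),$$
and hence with the symmetric algebra of $V_0$ as a module over $k[T]$.

Decompose $V_0$ into cyclic modules by invariant factors. Multiplying a nonconstant monomial in the cyclic generators by the generator of the largest summand does not change its annihilator in $k[T]$. So $N$ has no socle in positive degrees, and $s$ is a linear form in $\langle x,y\rangle$.

Renaming, we may assume $s=x$. Then $W=xV+yV'$ for some subspace $V'\subseteq V$. Thus $I$ is monomial in suitable coordinates, and the Taylor resolution gives the bound.

Assume from now on that $\sigma\ge1$. Adding a block $D_1$ multiplies $P_N$ by $1+t$ and increases $\dim G$ by two. This preserves (5.1). By Lemma 5.1, it suffices to verify (5.1) for the direct sum of $D_2^{\oplus\sigma}$ and a regular part with $\sigma+\mu\le3$. A block $D_2$ imposes the relations
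$$v_1e_2=v_2e_1=0,\qquad v_1e_1=-v_2e_2.$$

**Case $\sigma=1$, $\mu\le2$.** First, $N_T$ has a linear resolution. To see this, use a row operation to assume $T(T-\lambda)=0$. Then $T$ is a scalar modulo $\ker T$, so the minors $v\,Tv'-v'\,Tv$ lie in the ideal $(\ker T)$. Thus $Se_1=S/(\ker T)$ and $N_T/Se_1=S/(TV_0)$. Both have linear resolutions, and so does $N_T$.

Consequently, $\operatorname{Tor}^S(N_T,k)$ is the space $\mathcal T$ of Koszul cycles $\zeta=\omega e_1+\omega'e_2$ with $\omega,\omega'\in\bigwedge V_0$. In positive homological degrees the map $\zeta\mapsto\omega$ is injective, because no nonzero column of the regular part has first entry zero. In degree zero it has rank one.

The element $v_1e_1\in N$ is killed by $v_1$ and $v_2$. It is also killed by $V_0$, since $v\,v_1e_1=-(Tv)\,v_1e_2=0$. So there is an exact sequence
$$0\to k\to N\to N_T\to0,$$
where $v_1,v_2$ act as zero on $N_T$. Let $\eta_1,\eta_2$ be the Koszul generators corresponding to $v_1,v_2$. The connecting map $\bigwedge(\eta_1,\eta_2)\otimes\mathcal T\to\bigwedge V$ satisfies
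$$\eta_1\zeta\mapsto\omega,\qquad\eta_1\eta_2\zeta\mapsto\eta_2\omega+\eta_1\omega'.$$
The generating function $\rho$ of its ranks, indexed by degree in the target, therefore satisfies $\rho\ge(1+t)P_{N_T}-1$. Here $P_{N_T}$ is computed over $S$. Hence
$$P_N=(1+t)^2P_{N_T}+(1+t)^{\dim V}-(1+t)\rho\le(1+t)^{\dim V}+1+t.$$
Since $\dim V=\dim G-1$, this is (5.1).

**Case $\sigma\in\{2,3\}$, $\mu=0$.** Here $N$ has Hilbert function $(2,\sigma,0,\dots)$, in $2\sigma$ variables. Let $\eta_j,\eta_j'$ be the Koszul generators of the $j$th block. The element $\omega e_1+\omega'e_2$ is a cycle exactly when
$$\partial\omega/\partial\eta_j=\partial\omega'/\partial\eta'_j\quad\text{for all }j.$$
These equations imply that no monomial of $\omega$ or $\omega'$ contains both $\eta_j$ and $\eta_j'$.

Fix a set of $i$ blocks. Order the factors of each monomial by block, and index the monomial by its set $F$ of primed factors. The equations become $\omega_F=\omega'_{F\cup\{j\}}$ for $j\notin F$. They leave one parameter for each $|F|=0,\dots,i-1$, together with $\omega'_\varnothing$ and the fully primed coefficient of $\omega$.

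So these cycles span a space of dimension $\lambda_i=(i+2)\binom\sigma i$ in homological degree $i$. It follows that
$$\beta_i(N)=\lambda_i+\lambda_{i+1}+\sigma\binom{2\sigma}i-2\binom{2\sigma}{i+1}.$$
This gives the following values.

| $\sigma$ | coefficients of $P_N$ | coefficients of $(1+t)^{3\sigma-1}+1+t$ |
|---|---|---|
| 2 | $2,6,8,6,2$ | $2,6,10,10,5,1$ |
| 3 | $2,9,22,35,33,16,3$ | $2,9,28,56,70,56,28,8,1$ |

So (5.1) holds.

**Case $\sigma=2$, $\mu=1$.** After a row operation, the regular columns are $(v,0)$ with $v\in V_0$. By Kronecker's classification, the other two blocks are still isomorphic to $D_2$. Let $N_D$ be the module of $D_2^{\oplus2}$, over its polynomial ring $Q_D$ in four variables.

The submodule $Q_De_1\subseteq N_D$ has Hilbert function $(1,2,0,\dots)$. Its Betti polynomial is therefore $(1+t)^2(1+3t+2t^2)\le(1+t)^5$. There is an exact sequence
$$0\to Q_De_1\otimes_kS_{>0}\to N_D\otimes_kS\to N\to0.$$
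Put $n_0=\dim V_0$. With the previous case, this sequence gives
$$P_N\le(1+t)^5+1+t+(1+t)^5\bigl((1+t)^{n_0}-1\bigr)=(1+t)^{n_0+5}+1+t.$$
Since $\dim G=n_0+6$, this is (5.1). The proof of Theorem 2 is complete. $\square$
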